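\documentclass[titlepage,11pt]{article}
\usepackage{latexsym}
\usepackage{amsfonts}
\usepackage{amsmath}
\newcommand\bbox{\hfill\quad\rule{4pt}{8pt}\bigbreak}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }

\title{Near-linear stable sets, ordered forests\\ and box-Delaunay graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The box-Delaunay graph of a set of points joins two of them when the axis-parallel box that they span contains
no third point. We prove that for $n$ points in the plane this graph has a stable set of size
$n^{1-O(1/\log\log n)}$. This confirms a conjecture of Chen, Pach, Szegedy and Tardos; the best previous bound was
about $n^{0.63}$. It follows that $n$ points have a conflict-free colouring with respect to axis-parallel rectangles
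with $n^{o(1)}$ colours.

We also show that both statements fail in three dimensions, where every stable set may have size at most $n^{1-c}$.
The same construction gives triangle-free ordered graphs with polynomial chromatic number and with no induced copy of a
certain four-vertex ordered path. This disproves Tomon's conjecture that excluding an ordered forest
and a clique forces a near-linear stable set.
\end{abstract}

\section{Introduction}

Graphs here are finite and simple. We use $|G|$, $\alpha(G)$, $\omega(G)$ and $\chi(G)$ for the number of vertices,
the stability number, the clique number and the chromatic number of $G$. Two disjoint sets of vertices form a
{\em pure pair} if all of the edges between them are present, or none is. An {\em ordered graph} is a graph with a
linear order on its vertex set, and containment of ordered graphs must respect the orders.
Logarithms are to base two unless another base is shown.

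Chudnovsky, Scott, Seymour and Spirkl proved that a sparse graph has a pure pair of linear size if it has no
induced copy of a fixed forest~\cite{pure1}, or no induced subdivision of a fixed graph~\cite{pure2}. At the end
of~\cite{pure2} they compared the classes that have such pairs with the classes in which $\chi$ is bounded by a function
of $\omega$. Neither property implies the other. But for both of their classes the comparison turned out to be
nearly right: Nguyen, Scott and Seymour~\cite{nsstrees,nsssubdiv} showed that every member $G$ with bounded clique number
has a stable set of size $|G|^{1-o(1)}$. (For stronger and more general results, see Bierbaumer and
Buci\'c~\cite{bb} and Tomon~\cite{tomondeg}.)

The natural next case is that of ordered forests. Scott, Seymour and Spirkl~\cite{pure6} proved that excluding an
ordered forest and its complement forces a pure pair of size $|G|^{1-o(1)}$, and Tomon~\cite{tomon} proposed
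the matching statement for stable sets:

\begin{thm}\label{orderedconj}
{\bf Conjecture: }Let $F$ be an ordered forest, let $k\ge 1$ and let $\epsilon>0$. Then $\chi(G)\le |G|^{\epsilon}$ for
every sufficiently large ordered graph $G$ with $\omega(G)\le k$ and with no induced copy of $F$.
\end{thm}

Much of the interest of \ref{orderedconj} comes from an older problem, which it would solve.
A finite set $P\subseteq \R^d$ is in {\em general position} if no two of its points agree in any coordinate; all our point sets
are assumed to be of this kind. The {\em box-Delaunay graph} $D(P)$ has vertex set $P$, and two points are adjacent
if the smallest closed axis-parallel box containing them contains no other point of $P$.
Even, Lotker, Ron and Smorodinsky~\cite{elrs} and Har-Peled and Smorodinsky~\cite{hs} asked how large a stable set
$D(P)$ must have when $d=2$. Chen, Pach, Szegedy and Tardos~\cite{cpst} showed that it need not have one of linear size, and
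proposed the following.

\begin{thm}\label{cpstconj}
{\bf Conjecture: }For every set $P$ of $n$ points in the plane, $\alpha(D(P))\ge n^{1-o(1)}$.
\end{thm}

The Erd\H{o}s--Szekeres theorem on monotone subsequences gives a bound of order $n^{1/2}$. The exponent was raised by
Ajwani, Elbassioni, Govindarajan and Ray~\cite{aegr}, and then by Chan~\cite{chan}, whose bound $\Omega(n^{0.631})$
is the best that was known. In the other direction, Tomon has found planar sets with
$\alpha(D(P))\le n2^{-\Omega(\sqrt{\log n})}$ (see~\cite{tomon}).

We settle both conjectures. Our main result is that \ref{cpstconj} is true:

\begin{thm}\label{plane}
If $n$ is sufficiently large, then every set $P$ of $n$ points in the plane satisfies
$$\alpha(D(P))\ge n^{1-20/\log\log n}.$$
\end{thm}

A colouring of $P$ is {\em conflict-free} if in every axis-parallel box that meets $P$, some colour
appears exactly once. These colourings were the motivation for~\cite{elrs,hs}, and all previous upper bounds
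on the number of colours needed in the plane were fixed powers of $n$. We obtain:

\begin{thm}\label{conflictfree}
If $n$ is sufficiently large, then every set of $n$ points in the plane has a conflict-free colouring with at most
$n^{21/\log\log n}$ colours.
\end{thm}

These are theorems about the plane, and they fail in every higher dimension:

\begin{thm}\label{space}
There exists $c>0$ such that for all $d\ge 3$ and all sufficiently large $n$, some set $P$ of $n$ points in
$\R^d$ satisfies $\alpha(D(P))\le n^{1-c}$. In particular, every conflict-free colouring of $P$ uses at least $n^c$ colours.
\end{thm}

Finally, \ref{orderedconj} is false, and it fails for the very forest that connects it with \ref{cpstconj}.
A {\em cross-path} in an ordered graph consists of four vertices $a<b<c<d$ such that $ac,ad,bd$ are edges and $bc$ is not.
A graph with no cross-path has no induced copy of the ordered path with edges $ac,ad,bd$.
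Tomon~\cite{tomon} observed that \ref{cpstconj} would follow if triangle-free ordered graphs with no cross-path
had near-linear stable sets, and he constructed such graphs with chromatic number $n^{\Omega(1/\log\log n)}$. We show:

\begin{thm}\label{ordered}
There exists $c>0$ such that for all sufficiently large $n$, there is a triangle-free ordered graph $G$ with $n$ vertices
and no cross-path, such that $\alpha(G)\le n^{1-c}$, and hence $\chi(G)\ge n^c$.
\end{thm}

In the next section we reduce all four theorems to two statements about partial orders. The first of these is proved
in sections \ref{sec:variation}--\ref{sec:plane}, and the second in section \ref{sec:construction}.
In the last section we return to pure pairs. The proofs are self-contained.

\section{Statement of results}

For $p,q\in \R^d$, we write $p<q$ if every coordinate of $p$ is less than the same coordinate of $q$.
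If $p,q\in P$ and $p<q$, and no $r\in P$ satisfies $p<r<q$, we say that $q$ {\em covers} $p$ in $P$.
The {\em cover graph} $H(P)$ has vertex set $P$, and two points are adjacent if one covers the other.
Thus the graphs $H(P)$ with $P\subseteq \R^d$ are the Hasse diagrams of the posets of dimension at most $d$.
They are triangle-free, and $H(P)$ is a subgraph of $D(P)$. If $X\subseteq P$, then every edge of $H(P)$ with both ends in $X$
is an edge of $H(X)$.

K\v{r}\'i\v{z} and Ne\v{s}et\v{r}il~\cite{kn} proved that these graphs have unbounded chromatic number when $d=2$, and Suk and
Tomon~\cite{st} found Hasse diagrams with polynomial chromatic number when the dimension is unrestricted. The next two
statements show that polynomial growth begins exactly at dimension three.

\begin{thm}\label{mainthm}
For all sufficiently large $n$, every set $P$ of at most $n$ points in the plane satisfies
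$$\alpha(H(P))\ge n^{-10/\log\log n}|P|.$$
\end{thm}

\begin{thm}\label{construction}
There exists $c_0>0$ such that for every integer $m\ge 1$, there is a set $P$ of $8^m$ points in $\R^3$, and a spanning
subgraph $F$ of $H(P)$, such that
\begin{itemize}
\item $\alpha(F)\le |P|^{1-c_0}$; and
\item when its vertices are ordered by their first coordinates, $F$ has no cross-path.
\end{itemize}
\end{thm}

\noindent{\bf Proof of \ref{plane} and \ref{conflictfree}, assuming \ref{mainthm}.\ \ }
Let $\delta=n^{-10/\log\log n}$, and let $X\subseteq P$. By \ref{mainthm}, $H(X)$ has a stable set $S$ with
$|S|\ge \delta|X|$. Reflect $S$ in a vertical line and apply \ref{mainthm} to the image; let $S'\subseteq S$
correspond to the stable set so obtained. An edge of $D(X)$ with both ends in $S$ is either an edge of $H(X)$, or
becomes an edge of the cover graph of the reflection of $S$. Hence $S'$ is stable in $D(X)$, and
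$|S'|\ge \delta^2|X|$. The case $X=P$ is \ref{plane}.

For \ref{conflictfree} we use the standard greedy colouring from~\cite{elrs,hs}. Let $P_1=P$. While $P_i\ne\emptyset$,
choose a stable set $S_i$ of $D(P_i)$ with $|S_i|\ge \delta^2|P_i|$, give its members colour $i$, and let
$P_{i+1}=P_i\setminus S_i$. This uses at most $\delta^{-2}\log n+1\le n^{21/\log\log n}$ colours.
Let $R$ be a rectangle that meets $P$, and let $i$ be the largest colour that appears in $R$. Then $R\cap P_i\subseteq S_i$. If this
set had two or more members, two of them spanning a box of minimum area would be adjacent in $D(P_i)$, which is impossible.
So colour $i$ appears exactly once in $R$. This proves \ref{plane} and \ref{conflictfree}.~\bbox

\noindent{\bf Proof of \ref{space} and \ref{ordered}, assuming \ref{construction}.\ \ }
Let $c=c_0/2$. Choose $m$ with $8^{m-1}<n\le 8^m$, let $P,F$ be as in \ref{construction}, and let $X$ be a set of $n$
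points of $P$. For large $n$ we have $\alpha(F[X])\le (8n)^{1-c_0}\le n^{1-c}$. Since $F[X]$ is a subgraph of $H(X)$,
it is triangle-free, and \ref{ordered} follows. It is also a subgraph of $D(X)$, and repeating a coordinate of $X$ does
not change $D(X)$. Since every conflict-free colouring is a proper colouring of $D(X)$, \ref{space} follows too.~\bbox

Here is the plan for \ref{mainthm}. As in~\cite{aegr,chan}, we cut the plane into grid cells, but we use grids of many widths
and heights at once. After discarding some points, we find a sequence of grids whose cells are antichains, such that every edge
joins two nearby cells in one of these grids. A random choice of cells would destroy the edges belonging to any one grid,
but we cannot afford a separate choice for each grid. Antichains in the plane are one-dimensional, and it follows that one
choice can serve a whole run of consecutive grids, provided that the number of nonempty cells is
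nearly monotone along the run. So we begin with a lemma that finds long, nearly monotone runs.

\section{Nearly monotone intervals}\label{sec:variation}

In this section an {\em interval} is a set of consecutive integers, and ``between'' includes the ends.
The lemma is a simple instance of the method known as coarse differentiation (see, for instance,~\cite{efw}).

\begin{thm}\label{variation}
Let $g$ be a real function on the interval $\{a,\ldots,b\}$, with $\sum_{a\le t<b}|g(t+1)-g(t)|\le T$, and let $\ell\ge 1$
be an integer. Then for some $k\le 3^{\ell}$ there are intervals $I_1,\ldots,I_k$ with union $\{a,\ldots,b\}$, and for
each $r\in\{1,\ldots,k\}$ an end $e_r$ of $I_r$ and a number $d_r\ge 0$, such that
\begin{itemize}
\item $d_1+\cdots+d_k\le T/(2\ell)$; and
\item $g(u)\le g(t)+d_r$ whenever $t\in I_r$ and $u$ is between $t$ and $e_r$.
\end{itemize}
\end{thm}
\Proof
For $k\ge 1$, let $V(k)$ be the maximum of $\sum_{1\le r\le k}|g(t_r)-g(t_{r-1})|$ over all sequences of integers
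$a=t_0\le t_1\le\cdots\le t_k=b$. Then $0\le V(1)\le V(3)\le\cdots\le V(3^{\ell})\le T$, and so there exists
$k\le 3^{\ell-1}$ with $V(3k)-V(k)\le T/\ell$. Take a sequence attaining $V(k)$, and let $I_r=\{t_{r-1},\ldots,t_r\}$.
Name the ends of $I_r$ as $e_r,e_r'$, where $g(e_r)\le g(e_r')$. Choose $t\in I_r$, and $u$ between $t$ and $e_r$,
with $g(u)-g(t)$ maximum, and let $d_r$ be this maximum. Then $d_r\ge 0$, and the second bullet holds. Moreover,
$$|g(e_r')-g(t)|+|g(t)-g(u)|+|g(u)-g(e_r)|\ge g(e_r')-g(e_r)+2d_r.$$
By inserting these two numbers $t,u$ into the sequence, for every $r$, we deduce that $V(3k)\ge V(k)+2(d_1+\cdots+d_k)$.
This gives the first bullet, and proves \ref{variation}.~\bbox

\section{Cells}\label{sec:cells}

Throughout this section, $K,M\ge 2$ are integers and $P$ is a nonempty set of at most $K^M$ points in the plane.
The graph $H(P)$ depends only on the two orders of the points, so we may assume that all coordinates belong to
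$\{0,\ldots,K^M-1\}$. We write each coordinate in base $K$ with exactly $M$ digits, most significant first.

Let $0\le i,j\le M$. Say two points of $P$ are equivalent if their $x$-coordinates have the same first $i$ digits and their
$y$-coordinates have the same first $j$ digits. The equivalence classes are the {\em $(i,j)$-cells}.
Increasing $i$ or $j$ by one divides each cell into at most $K$ cells. If $i=M$ or $j=M$, every cell is a single point.
An {\em antichain} is a set with no two points $p<q$.

\begin{thm}\label{staircase}
There is a set $X_0\subseteq P$ with $|X_0|\ge 4^{-M-1}|P|$, and there are pairs $(i_t,j_t)\in\{1,\ldots,M\}^2$ for
$1\le t\le 2M-1$, with the following properties:
\begin{itemize}
\item for $1\le t<2M-1$, $(i_{t+1},j_{t+1})$ equals $(i_t-1,j_t)$ or $(i_t,j_t+1)$;
\item for each $t$, every $(i_t,j_t)$-cell meets $X_0$ in an antichain; and
\item for every edge $pq$ of $H(P)$ with $p,q\in X_0$, there exists $t$ such that $p,q$ lie in the same
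$(i_t-1,j_t-1)$-cell.
\end{itemize}
\end{thm}
\Proof
For $p\in P$, let $U(p)$ be the set of all $(i,j)\in\{0,\ldots,M\}^2$ such that the $(i,j)$-cell containing $p$ has no point
$r>p$. This set is closed under increasing $i$ or $j$, and contains every pair with $i=M$ or $j=M$. A set closed in this way is
determined by its boundary, a monotone lattice path with $2M+2$ steps. Hence there is a set $U$, and a set $X_0\subseteq P$ with
$|X_0|\ge 4^{-M-1}|P|$, such that $U(p)=U$ for all $p\in X_0$.

For $1\le t\le 2M-1$, let $(i_t,j_t)$ be the member of $U\cap \{1,\ldots,M\}^2$ with $j_t-i_t=t-M$ and with $i_t$ minimum.
There is such a member, because the last pair on this diagonal has a coordinate equal to $M$.
The second bullet holds since $(i_t,j_t)\in U$.

For the first bullet, let $t<2M-1$ and write $(i,j)=(i_t,j_t)$. If $j<M$ then $(i,j+1)\in U$; and if $j=M$ then $i\ge 2$ and
$(i-1,M)\in U$. In either case $i_{t+1}\le i$. If $i_{t+1}\le i-2$, then $1\le j_{t+1}\le j-1$, and so
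$(i-1,j-1)\in U\cap \{1,\ldots,M\}^2$, contrary to the choice of $i_t$. So $i_{t+1}\in\{i-1,i\}$, as required.

For the third bullet, suppose that $q$ covers $p$. Let their $x$-coordinates first differ in the $i$th digit, and their
$y$-coordinates in the $j$th. Then $p,q$ lie in the same $(i-1,j-1)$-cell, and so $(i-1,j-1)\notin U$.
Every point $r$ in the $(i,j)$-cell containing $p$ satisfies $r<q$. Since $q$ covers $p$, no such point satisfies $r>p$; and so
$(i,j)\in U$. Consequently $(i,j)=(i_t,j_t)$, where $t=j-i+M$. This proves \ref{staircase}.~\bbox

Fix $X_0$ and the pairs $(i_t,j_t)$ as in \ref{staircase}, and let us call an $(i_t,j_t)$-cell a {\em $t$-cell}.
The next lemma contains the special property of the plane that we need.

\begin{thm}\label{intervals}
Let $X\subseteq X_0$ be nonempty. For $1\le s,t\le 2M-1$, let $N(t)$ be the number of $t$-cells that meet $X$, and let
$N(s,t)$ be the number of pairs $(C,C')$ such that $C$ is an $s$-cell, $C'$ is a $t$-cell and $C\cap C'\cap X\ne\emptyset$. Then
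\begin{itemize}
\item $1/K\le N(t+1)/N(t)\le K$ for $1\le t<2M-1$; and
\item $N(s,t)\le 2M\max_u N(u)$, where the maximum is over all $u$ between $s$ and $t$.
\end{itemize}
\end{thm}
\Proof
One of the partitions into $t$-cells and into $(t+1)$-cells is obtained from the other by dividing each cell into at most
$K$ cells. This gives the first bullet, and shows that $N(t,t+1)=\max(N(t),N(t+1))$. Since $N(t,t)=N(t)$ and
$N(s,t)=N(t,s)$, the second bullet will follow by induction on $|t-s|$ from the inequality
$$N(s,t)\le N(s,u)+N(u,t)\qquad (s\le u\le t).$$
To prove this, note that $i_s\ge i_u\ge i_t$ and $j_s\le j_u\le j_t$. So $N(s,u)$, $N(u,t)$ and $N(s,t)$ count the
$(i_s,j_u)$-cells, the $(i_u,j_t)$-cells and the $(i_s,j_t)$-cells that meet $X$, respectively. Each of these cells is
included in a $u$-cell.

Let $C$ be a $u$-cell that meets $X$. Since $C\cap X$ is an antichain, listing its points by increasing $x$-coordinate also lists them by
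decreasing $y$-coordinate. The $(i_s,j_u)$-cells partition $C\cap X$ according to initial digits of $x$, and so they cut the list
into intervals, say $a$ of them. The $(i_u,j_t)$-cells partition it according to initial digits of $y$, and so they also cut it into
intervals, say $b$ of them. The $(i_s,j_t)$-cells give the common refinement of these two partitions, which has at most $a+b-1$
parts. Summing over all choices of $C$ gives the inequality. This proves \ref{intervals}.~\bbox

\section{The proof in the plane}\label{sec:plane}

We can now prove \ref{mainthm}, which we restate:

\begin{thm}\label{mainthm2}
For all sufficiently large $n$, every set $P$ of at most $n$ points in the plane satisfies
$$\alpha(H(P))\ge n^{-10/\log\log n}|P|.$$
\end{thm}
\Proof
We may assume that $P\ne\emptyset$. Define
$$M=\lfloor(\log n)^{1/3}\rfloor,\quad K=\lceil n^{1/M}\rceil,\quad Q=4^{M+1}(\log n+1)^{2M},\quad
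\ell=\left\lfloor \tfrac12\log_3M\right\rfloor.$$
Then $|P|\le K^M$. Also, $\log K$ has order $(\log n)^{2/3}$, while $\log Q$ has order $(\log n)^{1/3}\log\log n$.
So for large $n$ we have $\ell\ge 1$, $Q\le K$ and $128M^3\le K$. Let $X_0$ and the $t$-cells be as in
section \ref{sec:cells}.
\\
\\
(1) {\em There exists $X\subseteq X_0$ with $|X|\ge |P|/Q$ such that for every $t$, each $t$-cell that meets $X$ has at most
$2Q|X|/N(t)$ points, where $N(t)$ is the number of $t$-cells that meet $X$.}
\\
\\
For $p\in X_0$ and each $t$, record the number $\lfloor\log|C|\rfloor$, where $C$ is the $t$-cell containing $p$. There are at most
$(\log n+1)^{2M}$ possible lists of numbers. Let $X$ be the set of points with the most common list; then $|X|\ge |P|/Q$.
For each $t$, the $t$-cells that meet $X$ are disjoint subsets of $P$, and their sizes are within a factor two of each other.
So each has size at most $2|P|/N(t)\le 2Q|X|/N(t)$. This proves (1).

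\bigskip

Let $g(t)=\log N(t)$ for $1\le t\le 2M-1$. By \ref{intervals}, we may apply \ref{variation} to $g$ with $T=2M\log K$.
We obtain $k\le 3^{\ell}\le \sqrt{M}$, and intervals $I_r$, ends $e_r$ and numbers $d_r$ for $1\le r\le k$, with
$$d_1+\cdots+d_k\le (M/\ell)\log K.$$
For each $t$, fix an index $r(t)$ with $t\in I_{r(t)}$. From the second bullets of \ref{variation} and \ref{intervals},
$$N(t,e_r)\le 2M\,2^{d_r}N(t)\qquad\mbox{when }r=r(t).$$
Let $W_r=16M^2Q\,2^{d_r}$. We say that a $t$-cell $C$ is {\em scattered} if $C\cap X$ meets more than $W_r$ of the
$e_r$-cells, where $r=r(t)$. Let $Y$ be the set of all points of $X$ that, for every $t$, belong to no scattered $t$-cell.
\\
\\
(2) {\em $|Y|\ge |X|/2$.}
\\
\\
Fix $t$, and let $r=r(t)$. The number of scattered $t$-cells is at most $N(t,e_r)/W_r\le N(t)/(8MQ)$. By (1), together they
contain at most $|X|/(4M)$ points. There are fewer than $2M$ values of $t$, and this proves (2).

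\bigskip

Let $G=H(P)[Y]$. For each edge of $G$, choose $t$ as in the third bullet of \ref{staircase}; we call $t$ the {\em type} of the
edge, and $r(t)$ its {\em class}. Let $B_r=2MK^2W_r$.
\\
\\
(3) {\em Let $p\in Y$ and $1\le r\le k$. At most $B_r$ of the $e_r$-cells contain a vertex joined to $p$ by an edge of class $r$,
and none of these cells contains $p$.}
\\
\\
Let $r(t)=r$. The vertices joined to $p$ by edges of type $t$ all lie in the $(i_t-1,j_t-1)$-cell containing $p$, and hence in at
most $K^2$ of the $t$-cells. A $t$-cell that contains such a vertex is not scattered, since the vertex is in $Y$. So these vertices
lie in at most $K^2W_r$ of the $e_r$-cells, and summing over $t$ gives the first assertion. The second holds because the ends of an
edge are comparable, and every $e_r$-cell meets $Y$ in an antichain. This proves (3).

\bigskip

For each $r\in\{1,\ldots,k\}$ we perform a random trial, in which each $e_r$-cell is selected with probability
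$1/(2B_r)$. All selections, in all trials, are made independently. A vertex $p\in Y$ {\em survives} the $r$th trial if
the $e_r$-cell containing $p$ is selected, and none of the cells described in (3) is selected. By (3), this has probability at least
$$\frac{1}{2B_r}\left(1-\frac{B_r}{2B_r}\right)=\frac{1}{4B_r}=\frac{1}{128M^3K^2Q\,2^{d_r}}\ge K^{-4}2^{-d_r}.$$
The two ends of an edge of class $r$ cannot both survive the $r$th trial. Hence the vertices that survive all $k$ trials form a stable
set of $H(P)$. By (1) and (2), its expected size is at least
$$|Y|\,K^{-4k}\,2^{-(d_1+\cdots+d_k)}\ge \tfrac12|P|\,K^{-1-4\sqrt{M}-M/\ell}.$$
Now $M\log K=(1+o(1))\log n$, and $\ell=(1+o(1))(\log\log n)/(6\log 3)$, and $\sqrt{M}=o(M/\ell)$. Consequently
$$\log\frac{|P|}{\alpha(H(P))}\le (6\log 3+o(1))\frac{\log n}{\log\log n},$$
where the term $o(1)$ depends only on $n$. Since $6\log 3<10$, this proves \ref{mainthm2}.~\bbox

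\section{A construction in three dimensions}\label{sec:construction}

In this section we prove \ref{construction}. Let $\Omega=\{0,1\}^3$; we call its members {\em letters}.
For a letter $w=(\tau,\mu,\sigma)$, define
$$\eta=\sigma+\tau\mu\in\{0,1,2\},\qquad A(w)=(\tau,\eta),\qquad B(w)=(\mu,\sigma).$$
We think of $A$ and $B$ as two partial views of a letter. A letter is determined by $A$ and $\mu$, and it is also determined by $B$ and $\tau$.

Let $m\ge 0$. A {\em word} is a sequence $v=(v_1,\ldots,v_m)$ of letters, and we write $\tau_i,\mu_i,\sigma_i,\eta_i$ for the
numbers belonging to its $i$th letter. For $1\le j\le m$, two words $u,v$ are {\em $j$-alike} if
\begin{itemize}
\item $B(u_i)=B(v_i)$ for all $i<j$;
\item $u_j,v_j$ have the same value of $\tau$, and the same value of $\mu$; and
\item $A(u_i)=A(v_i)$ for all $i>j$.
\end{itemize}
This is an equivalence relation. Two $j$-alike words $u,v$ are {\em $j$-twins} if $u_j=v_j$. Let $F_m$ be the graph with vertex set
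$\Omega^m$ in which $u,v$ are adjacent if for some $j$ they are $j$-alike and $u_j\ne v_j$. In this case $j$ is
the first index with $B(u_j)\ne B(v_j)$, and we call it the {\em level} of the edge. If $uv$ is an edge of level $j$, then every
$j$-twin of $u$ is adjacent to $v$.

We first bound the stable sets of $F_m$. The argument is an induction on $m$ with $L^2$-norms, similar to the proof that maximal
correlation tensorizes~\cite{witsenhausen}. Expectations are with respect to uniform measure, $\|f\|$ means $(\E f^2)^{1/2}$,
and $1_S$ is the indicator function of $S$. A real function on $\Omega^m$ is {\em $A$-measurable} if its value at $v$
depends only on $A(v_1),\ldots,A(v_m)$.

\begin{thm}\label{contraction}
There exists $\rho\in(0,1)$ such that for every $A$-measurable function $\phi$ on $\Omega$, and every proper subset $S$ of $\Omega$,
$$\left\|\E[\phi 1_S\mid B]\right\|\le \rho\|\phi\|.$$
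\end{thm}
\Proof
We have $\|\E[\phi 1_S\mid B]\|\le \|\phi 1_S\|\le \|\phi\|$. Suppose that equality holds throughout. Then $\phi$ vanishes outside
$S$, and $\phi(w)$ depends only on $B(w)$, as well as depending only on $A(w)$. Writing letters as $\tau\mu\sigma$, consider the list
$$100,\ 000,\ 010,\ 110,\ 101,\ 001,\ 011,\ 111.$$
It contains every letter, and consecutive letters have the same value of $B$ and the same value of $A$, alternately.
So $\phi$ is constant, and since $S\ne\Omega$, it is zero. Thus the inequality is strict whenever $\|\phi\|=1$.
There are finitely many sets $S$, and the $A$-measurable functions of norm one form a compact set. This proves
\ref{contraction}.~\bbox

\begin{thm}\label{smallstable}
Let $\rho$ be as in \ref{contraction}. If $I$ is a stable set of $F_m$, and $f$ is a nonnegative $A$-measurable function on $\Omega^m$, then
$\E[f1_I]\le \rho^m\|f\|$. In particular, $\alpha(F_m)\le (8\rho)^m$.
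\end{thm}
\Proof
The claim is trivial when $m=0$, so let $m\ge 1$ and proceed by induction. Write words as $(w,v)$, where $w\in\Omega$ and
$v\in\Omega^{m-1}$. For each of the four values $b$ of $B$, let $I_b$ be the set of all $v$ such that $(w,v)\in I$ for some $w$
with $B(w)=b$. Then $I_b$ is stable in $F_{m-1}$; for if $v,v'$ are adjacent in $F_{m-1}$ and $B(w)=B(w')$, then $(w,v),(w',v')$ are adjacent in $F_m$.

For $v\in\Omega^{m-1}$, let $S_v$ be the set of all $w$ such that $(w,v')\in I$ for some $v'$ with $A(v_i')=A(v_i)$ for all $i$.
This set does not contain both $000$ and $001$, since otherwise $I$ would contain the ends of an edge of level one. Define
$$f_b(v)=\E_w\left[f(w,v)1_{S_v}(w)\mid B(w)=b\right].$$
Then $f_b$ is nonnegative and $A$-measurable. By \ref{contraction}, $\E_b f_b(v)^2\le \rho^2\,\E_w f(w,v)^2$ for every $v$.

If $(w,v)\in I$, then $w\in S_v$ and $v\in I_{B(w)}$. Hence, by the inductive hypothesis and the Cauchy--Schwarz inequality,
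$$\E[f1_I]\le \E_b\,\E_v\left[f_b(v)1_{I_b}(v)\right]\le \rho^{m-1}\,\E_b\|f_b\|
\le \rho^{m-1}\left(\E_v\,\E_b f_b(v)^2\right)^{1/2}\le \rho^m\|f\|.$$
The last assertion of the theorem is the case $f=1$. This proves \ref{smallstable}.~\bbox

Next we turn the words into points. Give each word $v$ the three {\em keys}
\begin{align*}
x(v)&=(\mu_1,\sigma_1,\ \mu_2,\sigma_2,\ \ldots,\ \mu_m,\sigma_m,\ \tau_1,\ldots,\tau_m),\\
y(v)&=(\tau_m,\eta_m,\ \tau_{m-1},\eta_{m-1},\ \ldots,\ \tau_1,\eta_1,\ -\mu_1,\ldots,-\mu_m),\\
z(v)&=(-\tau_m,\eta_m,\ -\tau_{m-1},\eta_{m-1},\ \ldots,\ -\tau_1,\eta_1,\ \mu_1,\ldots,\mu_m).
\end{align*}
Each key determines the word, so comparing keys lexicographically gives three linear orders of $\Omega^m$: the $x$-order, the
$y$-order and the $z$-order. We identify each word with the point of $\R^3$ whose coordinates are its positions in these three
orders. Let $P_m$ be the resulting set of $8^m$ points.

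Two words are $j$-alike if and only if their $x$-keys agree up to and including $\mu_j$, and their $y$-keys agree up to and
including $\tau_j$. For an edge of level $j$, the $x$-keys of its ends first differ at $\sigma_j$.

\begin{thm}\label{cover}
$F_m$ is a subgraph of $H(P_m)$.
\end{thm}
\Proof
We begin with:
\\
\\
(1) {\em If $u,v$ are distinct $j$-twins, then neither $u<v$ nor $v<u$.}
\\
\\
Suppose first that $u,v$ have different values of $\tau_i$ for some $i<j$, and choose such an $i$ maximum. For $i<h\le j$, the letters
$u_h,v_h$ have the same $B$ and the same $\tau$, and so are equal. Thus $A(u_h)=A(v_h)$ for all $h>i$. It follows that the $y$-keys
first differ at $\tau_i$, and the $z$-keys first differ at $-\tau_i$; so the $y$-order and the $z$-order disagree about $u,v$.

Otherwise $u_i=v_i$ for all $i\le j$, and hence $A(u_i)=A(v_i)$ for all $i$. Choose $i$ minimum with $u_i\ne v_i$. These two letters
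have different values of $\mu$. So the $x$-keys first differ at $\mu_i$, and the $y$-keys first differ at $-\mu_i$, and again two of
the orders disagree. This proves (1).

\bigskip

Let $uv$ be an edge of level $j$, where $u_j=(\tau,\mu,0)$ and $v_j=(\tau,\mu,1)$. The $x$-keys of $u,v$ first differ at $\sigma_j$,
and the other two keys first differ at $\eta_j$. In each case $u$ has the smaller entry, and so $u<v$. Suppose that $u<p<v$ for some
word $p$. Then each key of $p$ begins with the initial segment that is common to the corresponding keys of $u,v$. Hence $p$ is $j$-alike to
$u$ and $v$, and so is a $j$-twin of one of them, contrary to (1). Thus $v$ covers $u$. This proves \ref{cover}.~\bbox

\begin{thm}\label{nocrosspath}
With the $x$-order, $F_m$ has no cross-path.
\end{thm}
\Proof
We need the following observation.
\\
\\
(1) {\em Let $u,u'$ be $k$-twins, and let $uv$ be an edge of level $j\ge k$. If $u'$ lies between $u$ and $v$ in the $x$-order, then
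$u'$ is adjacent to $v$.}
\\
\\
The $x$-keys of $u,v$ agree up to and including $\mu_j$, and so the $x$-key of $u'$ agrees with them that far. Since $u,u'$ are
$k$-twins, $A(u_i)=A(u_i')$ for all $i\ge k$. In particular, $u_j,u_j'$ have the same $A$ and the same $\mu$, and so are equal.
Hence $u,u'$ are $j$-twins, and this proves (1).

\bigskip

Let $a,b,c,d$ be in increasing $x$-order, and suppose that $ac,ad,bd$ are edges. We must show that $b,c$ are adjacent. Let $ad$ have level $k$.
The $x$-keys of all four words agree up to and including $\mu_k$, and so $ac$ and $bd$ have level at least $k$. Also, $\sigma_k=0$
for $a$, and $\sigma_k=1$ for $d$.

If $\sigma_k=0$ for $b$, then $bd$ has level $k$, and so $a,b$ are $k$-twins. Then $b$ is adjacent to $c$, by (1) applied to the edge $ac$.
If $\sigma_k=1$ for $b$, then $\sigma_k=1$ for $c$ as well; so $ac$ has level $k$, and $d,c$ are $k$-twins. Then $c$ is adjacent
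to $b$, by (1) applied to the edge $db$. This proves \ref{nocrosspath}.~\bbox

\noindent{\bf Proof of \ref{construction}.\ \ }
Let $\rho$ be as in \ref{contraction}, and let $c_0=-(\log\rho)/3$. By \ref{smallstable},
$\alpha(F_m)\le (8\rho)^m=|P_m|^{1-c_0}$. So by \ref{cover} and \ref{nocrosspath}, the set $P_m$ and the graph $F_m$ have the
required properties. This proves \ref{construction}.~\bbox

\section{Pure pairs versus stable sets}

Let us return to the comparison made in~\cite{pure2}. Kor\'andi, Pach and Tomon~\cite{kpt} proved that if an $n\times n$
zero-one matrix does not contain a given non-constant $2\times 2$ matrix as a submatrix, then it has a constant submatrix with
$\Omega(n)$ rows and $\Omega(n)$ columns. We can apply this to the adjacency matrix between the first and second halves of an ordered graph
with no cross-path. It follows that such graphs have pure pairs of linear size; that is, the class of graphs that can be ordered with no
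cross-path has the strong Erd\H{o}s--Hajnal property. By \ref{ordered}, this class nevertheless contains triangle-free graphs with
polynomial chromatic number. So the passage from large pure pairs to near-linear stable sets, which works for forests and for
subdivisions, breaks down for an ordered path with four vertices.

When $P$ lies in the plane, $H(P)$ has no cross-path in the order of $x$-coordinates (see~\cite{tomon}).
Thus \ref{ordered} also shows that \ref{mainthm} cannot be derived from this property and the absence of triangles. The extra fact that we
used is in \ref{intervals}: an antichain in the plane has a linear order that both coordinates respect, so when it is cut
once by vertical lines and once by horizontal lines, the numbers of pieces add. In $\R^3$ they can multiply.

Two questions remain.
\begin{itemize}
\item What is the maximum of $n/\alpha(D(P))$ over all sets $P$ of $n$ points in the plane? By Tomon's construction and \ref{plane}, it lies
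between $2^{\Omega(\sqrt{\log n})}$ and $2^{O(\log n/\log\log n)}$.
\item Which ordered forests satisfy \ref{orderedconj}? By \ref{ordered}, none of them has an induced copy of the path with vertices
$a<b<c<d$ and edges $ac,ad,bd$.
\end{itemize}

\end{document}
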